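\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{para}[equation]{}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prp}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KO}{KO}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator*{\colim}{colim}

\title{Positive scalar curvature bands and stable isotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
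Two metrics of positive scalar curvature on a closed manifold $M$ are concordant if they are the ends of a band $M\times[0,1]$ of positive scalar curvature. We prove that concordant metrics become isotopic after multiplication by any closed manifold of dimension at least three, for example the $3$-torus or a Bott manifold. This answers the stable form of the question whether concordance implies isotopy. We also prove a multi-parameter version: once the Bott manifold is inverted, all homotopy groups of the space of positive scalar curvature metrics on a closed spin manifold are Stolz's bordism groups. In particular they are $8$-periodic, and they depend only on the dimension and the fundamental group.
\end{abstract}

\maketitle

\section{Introduction}\label{section:1}

The topology of positive scalar curvature (psc) is organized around two questions: whether the space $\cR^+(M)$ of psc metrics on a closed manifold $M$ is non-empty, and what its homotopy type is. For a spin $n$-manifold with fundamental group $\pi$, the Dirac operator addresses both, through the Rosenberg index in $\KO_n(C^*\pi)$ and through its secondary version, the index difference. Neither invariant notices multiplication by a Bott manifold $B$, that is, a closed simply connected spin $8$-manifold with $\hat A(B)=1$. Following Rosenberg and Stolz \cite{RS95}, one therefore asks both questions \emph{stably}, allowing products with copies of $B$.

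Schick \cite{Sch14} proposed that the maximal Rosenberg index contains every obstruction to existence that the Dirac operator can produce. Gromov's wide Riemannian bands \cite{Gro18} provided a test case. Zeidler \cite{Zei22} turned them into an index obstruction, and Kubota \cite{Kub21} showed that the Rosenberg index dominates it, by cutting a wide band, or a wide cube, one direction at a time. The stable existence problem has since been solved by Ma, Wang, Xie, Yu and Zhu \cite{MWXYZ}, building on \cite{OAI}: some $M\times B^j$ is psc if and only if the Dirac class of $M$ vanishes in $\KO_n^\pi(\underline E\pi)$.

This paper concerns the second question, in which bands have another role.

\begin{defn}
Two metrics $g_0,g_1\in\cR^+(M)$ are \emph{isotopic} if they lie in the same path component of $\cR^+(M)$. They are \emph{concordant} if there is a psc metric on $M\times\bR$ which equals $g_0+dt^2$ for $t\le0$ and $g_1+dt^2$ for $t\ge1$.
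\end{defn}

Isotopic metrics are concordant. The converse is a long-standing problem, see \cite[Section 6]{RS01}. It matters because the available tools only see concordance: the index difference is a concordance invariant, and Stolz's classification \cite{Sto} is a classification of concordance classes. In dimension three the space $\cR^+(M)$ is empty or contractible \cite{BK19}. In dimension four Ruberman \cite{Rub01} found concordant metrics which are not isotopic. In higher dimensions, Walsh \cite{Wal11} proved the converse on simply connected manifolds for those concordances which are built by Gromov--Lawson surgery. We are not aware of a result, stable or not, that applies to an arbitrary concordance in these dimensions. The difficulty is that the slices $M\times\{t\}$ of a psc band can carry any metric at all.

Our first main theorem says that the converse is true stably.

\begin{thm}\label{thm:main}
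Let $g_0$ and $g_1$ be concordant psc metrics on a closed manifold $M$. Let $(Y,h_Y)$ be a closed Riemannian manifold of dimension at least $3$ such that $g_0+h_Y$ and $g_1+h_Y$ are psc. Then $g_0+h_Y$ and $g_1+h_Y$ are isotopic.
\end{thm}

There is no spin assumption and no restriction on $\dim M$ or $\pi_1(M)$. The condition on $h_Y$ holds after scaling $h_Y$ up, and it holds for every scalar-flat metric, such as a flat metric on $T^3$. By Ruberman's examples the factor $Y$ cannot be omitted in this generality. From now on $(B,h_B)$ is a Ricci-flat Bott manifold; Joyce's manifolds with holonomy $\mathrm{Spin}(7)$ are examples \cite{Joy96}.

\begin{cor}\label{cor:main}
Two psc metrics on a closed manifold are Bott-stably isotopic if and only if they are Bott-stably concordant.
\end{cor}

The proof has two ingredients. The first is to cut the band obliquely. Let $G$ be the concordance, and choose a metric $h$ and a function $u$ on $Y$. We sweep out $(M\times\bR\times Y,G+h)$ by the hypersurfaces $\{t=u(y)+\tau\}$, each of which is a copy of $M\times Y$. Where $u$ is steep, such a hypersurface looks like the product of the \emph{whole} band with a level set of $u$, and so it inherits the positivity of $G$. The Gauss equation reduces the problem to a differential inequality for the pair $(h,u)$ alone.

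The second ingredient is a solution of this inequality. Steepness must fail at the critical points of $u$. But if $\dim Y\ge3$, the Hessian of a Morse function is definite on some $2$-plane at each critical point, and we insert a very small spherical cap in that plane. Its curvature outweighs all contributions of the band.

Some of these ideas have a history. Small caps and bent hypersurfaces come from the surgery theorem of Gromov and Lawson \cite{GL80}, and metrics adapted to Morse functions from \cite{Gaj87,Wal11}. Stretching a metric along a function by passing to a graph is used in \cite{SY81,OAI,MWXYZ}, where the function solves a nonlinear elliptic equation. Here it is written down by hand on the auxiliary factor. The statement itself resembles the product formula for Whitehead torsion \cite{KS65}, by which an $h$-cobordism becomes trivial after multiplication by a circle.

One pair $(h,u)$ serves a whole compact family of bands. We can therefore repeat the cut in several directions, as in Kubota's treatment of cubes \cite[Section 3]{Kub21}, and reach the higher homotopy groups. Let $R_d(\pi)$ be Stolz's bordism group of compact spin $d$-manifolds over $B\pi$ with a psc metric on the boundary. A map $S^k\to\cR^+(M)$ gives a psc metric on the boundary of $M\times D^{k+1}$, and this defines
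\[
\Phi\colon\pi_k(\cR^+(M),g)\to R_{n+k+1}(\pi).
\]
The definitions are recalled in Section \ref{section:cube}. Our second main theorem is the following.

\begin{thm}\label{thm:main2}
Let $M$ be a closed connected spin $n$-manifold with fundamental group $\pi$, and let $g\in\cR^+(M)$. For every $k\ge0$ the map $\Phi$ induces a bijection
\[
\pi_k^{\mathrm{st}}(M):=\colim_j\pi_k\bigl(\cR^+(M\times B^j),\,g+h_B+\dots+h_B\bigr)\;\longrightarrow\;\colim_jR_{n+k+1+8j}(\pi),
\]
which is an isomorphism of groups for $k\ge1$.
\end{thm}

Stolz \cite{Sto} defined an index map $\Ind\colon R_d(\pi)\to\KO_d(C^*\pi)$ compatible with multiplication by $B$, and $\Ind\circ\Phi$ is the index difference. So Theorem \ref{thm:main2} has the following immediate consequence.

\begin{cor}\label{cor:main2}
Up to isomorphism, $\pi_k^{\mathrm{st}}(M)$ depends only on $\pi$ and on $n+k$ modulo $8$. The index difference is injective, or surjective, on $\pi_k^{\mathrm{st}}(M)$ if and only if the same holds for $\Ind$ on $\colim_jR_{n+k+1+8j}(\pi)$.
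\end{cor}

The work of Hanke--Schick--Steimle \cite{HSS14}, Botvinnik--Ebert--Randal-Williams \cite{BERW17} and Ebert--Randal-Williams \cite{ERW19} bounds the homotopy groups of $\cR^+(M)$ from below by index theory. Theorem \ref{thm:main2} identifies the stable groups exactly, although in terms of bordism groups which are themselves not yet known.

The same cut gives a stable version of Rosenberg's $S^1$-stability conjecture \cite[Conjecture 1.24]{Ros07} for the whole space of metrics: stably, $\cR^+(M\times S^1)$ behaves like the free loop space of $\cR^+(M)$. The precise statement is Theorem \ref{thm:circle}.

Three problems are not settled here. We do not decide whether concordance implies isotopy in dimensions at least five without stabilization. We do not compute the groups $R_d(\pi)$. And we say nothing on the injectivity of the maximal assembly map, which is what remains of Schick's proposal on the existence side.

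\section{Proof of Theorem \ref{thm:main}}\label{section:main}

Positivity of scalar curvature is an open condition, so we may assume that all families of metrics are smooth. Two elementary facts are used throughout.

\begin{para}\label{para:slow}
Let $(Z,e)$ be a compact Riemannian manifold and $\phi\colon Z\to\cR^+(M)$ a smooth map. As $\lambda\to\infty$, the scalar curvature of the metric $\phi+\lambda^2e$ on $M\times Z$ converges uniformly to that of the fibers. Hence this metric is psc for large $\lambda$. We call it the \emph{suspension} of $\phi$. The convergence is uniform in additional compact parameters. It also holds for non-compact $M$ and $Z$ when the metrics and their derivatives are uniformly controlled.
\end{para}

\begin{para}\label{para:large}
For a closed manifold $Y$ and $\sigma>0$, the metrics on $Y$ with $\Sc>-\sigma$ form a path connected space. Indeed, two of them can be scaled up until the segment joining them has scalar curvature close to zero.
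\end{para}

\subsection{Scalar curvature of oblique slices}

Let $(W,G)$ and $(Y,h)$ be Riemannian manifolds with smooth functions $t\colon W\to\bR$ and $u\colon Y\to\bR$. Suppose that for some $K\ge1$
\begin{equation}\label{eq:bounds}
K^{-1}\le|dt|\le K,\qquad|\nabla^2t|\le K,\qquad|\Ric_G|\le K.
\end{equation}
For $0\le\ell<\infty$ let $\Sc_\ell$ be the scalar curvature of the metric $G+h+\ell^2(dt-du)^2$ on $W\times Y$. Let $\Sc_\infty$ be the scalar curvature of the level sets of $t-u$ in $(W\times Y,G+h)$.

\begin{lem}\label{lem:gauss}
There is a constant $c_0$, depending only on $K$ and the dimensions, with the following property. For every $\ell\in[0,\infty]$ and every point of $W\times Y$ there is a number $s\in[0,K^2]$ such that, at this point,
\[
\Sc_\ell\ge\Sc(G)+\Sc(h+s\,du^2)-c_0\,\frac{1+|\nabla^2u|_h}{1+|du|_h^2}.
\]
\end{lem}

\begin{proof}
We begin with $\ell=\infty$. Fix a point and let $\Sigma$ be the level set through it. Put $a=|dt|$ and $w^2=a^2+|du|^2$ at this point. The unit normal of $\Sigma$ is $(\nabla t-\nabla u)/w$, and its second fundamental form is the restriction of $(\nabla^2t-\nabla^2u)/w$. Write $Q(A,A')=\tr A\tr A'-\langle A,A'\rangle$ and $Q(A)=Q(A,A)$ for symmetric forms on $T\Sigma$. The Gauss equation reads
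\[
\Sc_\infty=\Sc(G)+\Sc(h)+w^{-2}\Bigl(-2\Ric_G(\nabla t,\nabla t)-2\Ric_h(\nabla u,\nabla u)+Q(\nabla^2t-\nabla^2u)\Bigr).
\]
Apply the same equation with $W$ replaced by its tangent space at the given point, and with $t$ replaced by its differential. The level set is then the product of a Euclidean space with $(Y,h+a^{-2}du^2)$, and its tangent space at the point is again $T\Sigma$. Subtracting the two equations gives
\begin{equation}\label{eq:gauss}
\Sc_\infty=\Sc(G)+\Sc(h+a^{-2}du^2)+w^{-2}\Bigl(-2\Ric_G(\nabla t,\nabla t)+Q(\nabla^2t)-2Q(\nabla^2t,\nabla^2u)\Bigr).
\end{equation}
By \eqref{eq:bounds} the bracket is bounded by a constant times $1+|\nabla^2u|$, and $w^2\ge K^{-2}(1+|du|^2)$. This proves the claim with $s=a^{-2}$.

For $0<\ell<\infty$ apply \eqref{eq:gauss} to $(W\times\bR,G+dr^2)$ and the function $t'=t-r/\ell$. The level set $\{t'=u\}$ is the graph $r=\ell(t-u)$, whose induced metric is $G+h+\ell^2(dt-du)^2$. The Hessian of $t'$ and the Ricci curvature in the direction $\nabla t'$ are those of $t$. The only change is that $a^2$ is replaced by the larger number $a^2+\ell^{-2}$. So the estimate holds with $s=(a^2+\ell^{-2})^{-1}$. For $\ell=0$ take $s=0$.
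\end{proof}

\begin{defn}
Let $C\ge1$. For a metric $h$ and a function $u$ on a manifold, put
\[
\cE_s(h,u):=\Sc(h+s\,du^2)-C\,\frac{1+|\nabla^2u|_h}{1+|du|_h^2}.
\]
The pair $(h,u)$ is \emph{$C$-steep} at a point if $\cE_s(h,u)>-1/C$ there for all $s\in[0,C]$. It is \emph{$C$-steep} if this holds everywhere.
\end{defn}

The condition is unchanged when $u$ is replaced by $\pm u+\mathrm{const}$. The Gauss equation for a graph gives
\begin{equation}\label{eq:graph}
\Sc(h+s\,du^2)=\Sc(h)+\frac{s}{1+s|du|^2}\Bigl(-2\Ric_h(\nabla u,\nabla u)+Q(\nabla^2u)\Bigr),
\end{equation}
where $Q$ is now formed with the metric $h+s\,du^2\ge h$. Thus $\cE_s(h,u)$ is a continuous function of $s$, the $2$-jet of $h$, and the first two derivatives of $u$. In dimension $m$ we have $|Q(\nabla^2u)|\le m|\nabla^2u|_h^2$, and the factor in front of the bracket is at most $|du|^{-2}$. Hence there is $\varepsilon_0=\varepsilon_0(C,m)>0$ such that $(h,u)$ is $C$-steep at every point where
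\begin{equation}\label{eq:tame}
|\Ric_h|\le\varepsilon_0,\qquad|du|\ge1/\varepsilon_0,\qquad|\nabla^2u|\le\varepsilon_0|du|.
\end{equation}

\subsection{Existence of steep pairs}

We fix $C\ge1$. We first treat a maximum in the plane, then a general critical point, and then a closed manifold.

\begin{lem}\label{lem:plane}
There is a $C$-steep pair $(\gamma_0,v_0)$ on $\bR^2$ which equals $(dy^2,-|y|^2)$ outside a compact set.
\end{lem}

\begin{proof}
We look for $\gamma_0=dr^2+b(r)^2d\vartheta^2$ and $v_0=v_0(r)$, where $b$ is increasing and $\mu:=-v_0'$ is non-negative and non-decreasing. For such a pair
\begin{equation}\label{eq:rot}
\tfrac12\Sc(\gamma_0+s\,dv_0^2)=-\frac{b''}{b(1+s\mu^2)}+\frac{s\mu\mu'b'}{b(1+s\mu^2)^2}\ge-\frac{b''}{b(1+s\mu^2)},\qquad|\nabla^2v_0|\le\mu'+\mu\frac{b'}{b}.
\end{equation}
Put $\varepsilon=1/(3C)$. Fix a smooth, odd, non-decreasing function $\mu_0$ which equals $1/\varepsilon$ on $[1,\infty)$.

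For small $\delta>0$ define $r_1\in(\delta,\pi\delta/2)$ by $\cot(r_1/\delta)=\varepsilon\delta$. On $[0,r_1]$ set
\[
b(r)=\delta\sin(r/\delta),\qquad\mu(r)=\mu_0(r/\delta).
\]
This pair is smooth at the origin. By \eqref{eq:rot}, on this cap
\[
\Sc(\gamma_0+s\,dv_0^2)\ge\frac{2\delta^{-2}}{1+C\varepsilon^{-2}}\quad(0\le s\le C),\qquad|\nabla^2v_0|\le\frac{c}{\delta},
\]
where $c$ depends only on $\mu_0$. We fix $\delta$ so small that $\cE_s>0$ on the cap.

At $r_1$ we have $b'/b=\varepsilon$ and $\mu=1/\varepsilon$. Extend $b$ to $[r_1,\infty)$ so that
\[
0<b'\le\varepsilon b,\qquad b''\le\varepsilon^2b,\qquad b'=1\ \text{ for large }r.
\]
To do this, let $b'/b$ decrease quickly to $\varepsilon/2$ and keep it there until $b'$ is close to $1$. Then let $b''$ decrease to $0$ in such a way that $b'$ arrives at $1$. Extend $\mu$ so that $0\le\mu'\le3$ on $[r_1,\infty)$ and $\mu=2b$ for large $r$. This is possible because $2b$ eventually exceeds $1/\varepsilon$ and has slope $2$. On $[r_1,\infty)$, \eqref{eq:rot} gives
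\[
\cE_s\ge-2\varepsilon^2-C\,\frac{4+\varepsilon\mu}{\mu^2}\ge-(2+5C)\varepsilon^2>-1/C.
\]
Choose the constant of integration so that $v_0=-b^2$ for large $r$. In the coordinates $y=b(r)(\cos\vartheta,\sin\vartheta)$ the pair has the required form.
\end{proof}

\begin{lem}\label{lem:local}
Let $m\ge3$ and let $q(x)=\sum\pm x_i^2$ be a non-degenerate quadratic form on $\bR^{m-2}$. For small $\eta>0$ there is a $C$-steep pair on $\bR^{m-2}\times\bR^2$ which equals $(dx^2+dy^2,\ \eta q(x)-|y|^2)$ outside a compact set.
\end{lem}

\begin{proof}
The idea is to use the cap of Lemma \ref{lem:plane} near $x=0$, and to remove it slowly where the slope in the $x$-direction has become large.

Let $(\gamma,v)$ be a pair on $\bR^2$, let $\zeta\in\bR^{m-2}$, and put $P=|\zeta|$ and $s'=s/(1+sP^2)$. Completing the square shows that $dx^2+\gamma+s(\langle\zeta,dx\rangle+dv)^2$ is isometric to the product of $\bR^{m-2}$ with $\gamma+s'dv^2$. Therefore
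\begin{equation}\label{eq:frozen}
\cE_s\bigl(dx^2+\gamma,\ \langle\zeta,x\rangle+v\bigr)=\Sc(\gamma+s'dv^2)-C\,\frac{1+|\nabla^2v|}{1+P^2+|dv|^2}.
\end{equation}
This has two consequences. Wherever $(\gamma,v)$ is $C$-steep, so is the pair on the left, for every $\zeta$. And as $P\to\infty$, the right side converges to $\Sc(\gamma)$, uniformly in $s\in[0,C]$ and on compact sets.

Next we join $\gamma_0$ to $dy^2$ by a smooth path $\gamma_\theta$, $\theta\in[0,1]$, with $\Sc(\gamma_\theta)>-1/C$. The inequality holds for $\gamma_0$ by steepness at $s=0$. First replace the coefficient matrix $\gamma_0(y)$ by $\gamma_0(y/\lambda)$ for $1\le\lambda\le\Lambda$, which divides the curvature by $\lambda^2$. Then interpolate linearly to $dy^2$; along this segment the curvature is $O(\Lambda^{-2})$. Put $v_\theta=(1-\theta)v_0-\theta|y|^2$. Outside a fixed disc $D$, all the pairs $(\gamma_\theta,v_\theta)$ equal $(\gamma_0,v_0)=(dy^2,-|y|^2)$. By \eqref{eq:frozen} there is $P_0>0$ such that
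\begin{equation}\label{eq:frozen2}
\bigl(dx^2+\gamma_\theta,\ \langle\zeta,x\rangle+v_\theta\bigr)\ \text{ is $C$-steep whenever $\theta=0$ or $|\zeta|\ge P_0$.}
\end{equation}

Choose a smooth function $\theta\colon\bR^{m-2}\to[0,1]$ which is $0$ for $|z|\le P_0$ and $1$ for $|z|\ge2P_0$. Define
\[
h_\eta=dx^2+\gamma_{\theta(\eta x)},\qquad u_\eta=\eta q(x)+v_{\theta(\eta x)}(y),\qquad0<\eta\le1.
\]
Let $L\ge2P_0$ be so large that $D\subset\{|y|\le L\}$. Outside the compact set $\{|\eta x|\le L,\ |y|\le L\}$ the pair is $(dx^2+dy^2,\eta q(x)-|y|^2)$. There $|du_\eta|\ge2L$ and $|\nabla^2u_\eta|\le2\sqrt m$, so \eqref{eq:tame} holds if $L$ is large. We fix such an $L$, which is independent of $\eta$.

At a point of the compact set put $z=\eta x$. The $2$-jet of $h_\eta$ and the first two derivatives of $u_\eta$ differ by $O(\eta)$ from those of the pair in \eqref{eq:frozen2} with $\theta=\theta(z)$ and $\zeta=\nabla q(z)$. Since $|\zeta|=2|z|$, that pair is $C$-steep. The parameters $(z,y,s)$ range over a compact set independent of $\eta$, and the inequality is strict. So $(h_\eta,u_\eta)$ is $C$-steep for small $\eta$.
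\end{proof}

\begin{prp}\label{prp:steep}
Every closed manifold $Y$ of dimension $m\ge3$ carries a $C$-steep pair.
\end{prp}

\begin{proof}
Let $f$ be a Morse function on $Y$. Since $m\ge3$, each critical point has index or coindex at least $2$. So it has a chart $(x,y)\in\bR^{m-2}\times\bR^2$ in which
\[
f=\mathrm{const}\pm\bigl(\eta q(x)-|y|^2\bigr).
\]
By rescaling $x$ we may take $\eta$ as in Lemma \ref{lem:local}. Choose a metric $h_1$ which is Euclidean on small disjoint balls in these charts, and consider $(h,u)=(\lambda^2h_1,\lambda^2f)$.

Outside the balls, $|\Ric_h|=O(\lambda^{-2})$ and $|\nabla^2u|=O(1)$, while $|du|$ is at least a positive constant times $\lambda$. So \eqref{eq:tame} holds there for large $\lambda$. On each ball, in the coordinates $(\lambda x,\lambda y)$, the pair is $(dx^2+dy^2,\ \mathrm{const}\pm(\eta q(x)-|y|^2))$, and the radius is proportional to $\lambda$. For large $\lambda$ the ball contains the compact set of Lemma \ref{lem:local}. We replace the pair on the ball by the one constructed there, with the appropriate sign and additive constant.
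\end{proof}

\subsection{Slicing a band}

Let $N$ be a closed manifold and $j\ge1$. Fix a product of a metric on $N$ with the Euclidean metric, and call it $\bar g$. We say that a set $\cG$ of metrics on $N\times\bR^j$ is \emph{controlled} if there is $\sigma>0$ with $G\ge\sigma\bar g$ and $\Sc(G)\ge\sigma$ for all $G\in\cG$, and if each covariant derivative $\bar\nabla^iG$, $i\ge0$, is bounded uniformly on $N\times\bR^j$ and in $G$.

Write the points of $\bR^j$ as $(x',t)$ with $t\in\bR$. Given a pair $(h,u)$ on $Y$, the \emph{slices} of $G$ are the metrics
\[
G_\tau:=F_\tau^*G+h,\qquad F_\tau(p,y,x')=(p,x',\tau+u(y)),\qquad\tau\in\bR,
\]
on $(N\times Y)\times\bR^{j-1}$. Thus $G_\tau$ is the metric induced by $G+h$ on $\{t-u=\tau\}$.

\begin{lem}\label{lem:slice}
Let $\cG$ be controlled, with constant $\sigma$, and let $Y$ be closed of dimension at least $3$. There is a pair $(h,u)$ on $Y$ such that:
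\begin{enumerate}
\item the slices $G_\tau$, for $G\in\cG$ and $\tau\in\bR$, have $\Sc\ge\sigma/2$ and form a controlled set;
\item the metrics $G+h+\ell^2(dt-du)^2$, for $G\in\cG$ and $\ell\ge0$, are psc;
\item $\Sc(h)>-\sigma/2$ and $\Sc(h+du^2)>-\sigma/2$.
\end{enumerate}
\end{lem}

\begin{proof}
The bounds \eqref{eq:bounds} hold with one constant $K$ for all $G\in\cG$. Take a $C$-steep pair with $C=\max\{c_0,K^2,2/\sigma\}$. Lemma \ref{lem:gauss} gives $\Sc_\ell\ge\sigma-1/C\ge\sigma/2$ for all $\ell\in[0,\infty]$. The remaining bounds in (1) follow from the formula for $G_\tau$ and the compactness of $Y$. Statement (3) follows from steepness at $s=0$ and $s=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A concordance $G$ on $M\times\bR$ is a product outside a compact set, so $\{G\}$ is controlled. Choose $(h,u)$ as in Lemma \ref{lem:slice}. The slices $G_\tau$ form a path in $\cR^+(M\times Y)$. If $\tau+u\le0$ on $Y$, then $G_\tau=g_0+h+du^2$. If $\tau+u\ge1$ on $Y$, then $G_\tau=g_1+h+du^2$. So these two metrics are isotopic.

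Let $\sigma_0$ be the smaller of the minima of $\Sc(g_0)$ and $\Sc(g_1)$. Both $h+du^2$ and $h_Y$ have $\Sc>-\sigma_0$. By \ref{para:large}, $g_i+h+du^2$ is isotopic to $g_i+h_Y$ for $i=0,1$.
\end{proof}

Corollary \ref{cor:main} is the case $Y=B$. We close this section with the statement on circles. Let $S^1=\bR/\bZ$ and let $A$ be a compact manifold. The suspension of a map $\phi\colon A\times S^1\to\cR^+(M)$ is the map $A\to\cR^+(M\times S^1)$ given by $a\mapsto\phi(a,t)+\ell^2dt^2$ for large $\ell$.

\begin{thm}\label{thm:circle}
Let $M$ be a closed manifold and $(Y,h_Y)$ a closed scalar-flat manifold of dimension at least $3$.
\begin{enumerate}
\item For every map $G\colon A\to\cR^+(M\times S^1)$, the map $G+h_Y$ is homotopic to the suspension of a map $A\times S^1\to\cR^+(M\times Y)$.
\item If $\phi_0,\phi_1\colon A\times S^1\to\cR^+(M)$ have homotopic suspensions, then $\phi_0+h_Y$ and $\phi_1+h_Y$ are homotopic.
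\end{enumerate}
\end{thm}

\begin{proof}
(1) The lifts of the metrics $G(a)$ to $M\times\bR$ form a controlled set. Choose $(h,u)$ as in Lemma \ref{lem:slice}. The slices are periodic in $\tau$, so they define a map $A\times S^1\to\cR^+(M\times Y)$. By \ref{para:large} and Lemma \ref{lem:slice}, $G+h_Y$ is homotopic to $G+h+\ell^2(dt-du)^2$ for any $\ell$. Pull this back by the shear $t=\tau+u(y)$, which is isotopic to the identity. In the coordinate $\xi=\ell\tau$, the result differs from the suspension $G_{\xi/\ell}+d\xi^2$ by $O(1/\ell)$ in $C^2$. For large $\ell$ the segment between the two consists of psc metrics.

(2) Take a homotopy between the suspensions for some large $\ell_0$. Prolong it at both ends by $\phi_i+\ell^2dt^2$, with $\ell$ increasing from $\ell_0$ to infinity. We obtain metrics indexed by $(a,\theta)\in A\times\bR$, together with a continuous function $\ell(\theta)$ which is $\ell_0$ along the given homotopy. Lifted to $M\times\bR$ and written in the coordinate $\ell(\theta)t$, these metrics form a controlled set.

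Choose $(h,u)$ for this set and take the slices at $\tau=\ell(\theta)z$, where $z\in S^1$. Near the two ends they are
\[
\phi_i\bigl(a,z+u/\ell(\theta)\bigr)+h+du^2,
\]
and they converge to the psc metrics $\phi_i(a,z)+h+du^2$. So the latter two maps are homotopic, and \ref{para:large} finishes the proof.
\end{proof}

\section{Slicing in several directions and the Stolz groups}\label{section:cube}

In this section we prove Theorem \ref{thm:main2}. Metrics on manifolds with boundary are assumed to be products near the boundary. We begin with the multi-parameter form of Theorem \ref{thm:main}, which needs no spin structure.

\begin{defn}
A map $\phi\colon S^k\to\cR^+(M)$ is \emph{null-concordant} if, for large $\lambda$, its suspension $\phi+\lambda^2g_{S^k}$ extends to a psc metric on $M\times D^{k+1}$.
\end{defn}

By \ref{para:slow} this does not depend on the large number $\lambda$. For $k=0$ it says that the two values of $\phi$ are concordant.

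\begin{prp}\label{prp:null}
Let $\phi\colon S^k\to\cR^+(M)$ be null-concordant. Let $Y=Y_0\times\dots\times Y_k$, where each $Y_i$ is closed of dimension at least $3$, and let $h_Y$ be a metric on $Y$ such that $\phi+h_Y$ takes values in $\cR^+(M\times Y)$. Then $\phi+h_Y$ is null-homotopic.
\end{prp}

\begin{proof}
Choose a metric $e$ on $\{|x|\ge1\}\subset\bR^{k+1}$ which is Euclidean for $|x|\ge2$ and equals $dr^2+g_{S^k}$ near $|x|=1$. For large $\lambda$ the metric $\phi(x/|x|)+\lambda^2e$ has uniformly positive scalar curvature, and by hypothesis it extends over $M\times D^{k+1}$. After rescaling $x$ we obtain a controlled metric $G$ on $M\times\bR^{k+1}$ which equals $\phi(x/|x|)+dx^2$ for large $|x|$.

Apply Lemma \ref{lem:slice} to $\{G\}$ and $Y_k$, then to the set of all slices and $Y_{k-1}$, and so on. After $k+1$ steps we have pairs $(h_i,u_i)$ on $Y_i$ and a family of metrics on $M\times Y$,
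\[
\psi_z=F_z^*G+\sum_ih_i,\qquad F_z(p,y)=(p,z+\mathbf u(y)),\qquad z\in\bR^{k+1},
\]
where $\mathbf u(y)=(u_0(y_0),\dots,u_k(y_k))$. Their scalar curvatures have a common positive lower bound. Put $\kappa=\sum_i(h_i+du_i^2)$. For large $|z|$,
\[
\psi_z=\phi\Bigl(\frac{z+\mathbf u}{|z+\mathbf u|}\Bigr)+\kappa.
\]
As $|z|\to\infty$, the difference between $\psi_z$ and $\phi(z/|z|)+\kappa$ tends to zero in $C^\infty$, uniformly in the direction of $z$. Hence $\phi+\kappa$ is psc, and $\psi$ extends to a continuous map from the radial compactification $D^{k+1}$ to $\cR^+(M\times Y)$ with boundary values $\phi+\kappa$. Finally, $\phi+\kappa$ is homotopic to $\phi+h_Y$ by \ref{para:large}.
\end{proof}

We now recall Stolz's groups. An element $[X,g_\partial]$ of $R_d(\pi)$ is represented by a compact spin $d$-manifold $X$ with a map to $B\pi$ and a psc metric $g_\partial$ on $\partial X$. It is zero if $g_\partial$ bounds a compact psc spin manifold $V$ over $B\pi$ such that $X\cup-V$ is spin null-bordant over $B\pi$. The class depends only on the isotopy class of $g_\partial$. Taking the product with $(B,h_B)$ gives a homomorphism $R_d(\pi)\to R_{d+8}(\pi)$, written $r\mapsto r\cdot B$. We use the following result.

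\begin{thm}[{Stolz \cite[Theorem 1.1]{Sto}, see also \cite[Section 5]{RS01}}]\label{thm:stolz}
Let $X$ be a compact connected spin manifold of dimension $d\ge5$ with fundamental group $\pi$, and let $g_\partial$ be a psc metric on the possibly empty boundary.
\begin{enumerate}
\item The metric $g_\partial$ extends to a psc metric on $X$ if and only if $[X,g_\partial]=0$ in $R_d(\pi)$.
\item If $G_0$ is such an extension, then $G\mapsto[X\times[0,1],G_0\cup G]$ is a bijection from the set of concordance classes of extensions, relative to the boundary, onto $R_{d+1}(\pi)$. Here $\partial(X\times[0,1])$ is identified with the double of $X$.
\end{enumerate}
\end{thm}

From now on $M$ is a closed connected spin $n$-manifold with fundamental group $\pi$. For $\phi\colon S^k\to\cR^+(M)$ put
\[
\Phi(\phi):=[M\times D^{k+1},\ \phi+\lambda^2e]\in R_{n+k+1}(\pi),
\]
where $e$ is any metric on $S^k$ and $\lambda$ is large. Apply \ref{para:slow} with $Z=S^k\times[0,1]$. This shows that $\Phi(\phi)$ is independent of $e$ and $\lambda$ and depends only on the free homotopy class of $\phi$. Taking for $Z$ the disc $D^{k+1}$ with two holes shows that $\Phi$ is a homomorphism on $\pi_k$ for $k\ge1$. Clearly $\Phi(\phi+h_B)=\Phi(\phi)\cdot B$.

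Proposition \ref{prp:null} will give the stable injectivity of $\Phi$. For surjectivity we interpolate between metrics on $M\times\bR^k$ and $k$-parameter families of metrics on $M$.

\begin{defn}
A \emph{$(j,p)$-family} on $M$ is a smooth family $G=(G^z)_{z\in\bR^p}$ of psc metrics on $M\times\bR^j$ with the following property. There is a metric $g\in\cR^+(M)$, called the \emph{base}, such that $G^z=g+dx^2$ over $x\in\bR^j$ whenever $(x,z)$ lies outside some compact set. A \emph{deformation} is a path of $(j,p)$-families with a common compact set. The base may vary along the path.
\end{defn}

Let $j+p=k\ge1$. We attach to a $(j,p)$-family a class $\iota(G)\in R_{n+k+1}(\pi)$. Suppose first that $p=0$. Fix a metric $e$ on $S^k=\bR^k\cup\{\infty\}$ which is Euclidean on the unit ball. For large $\lambda$, define a psc metric $\widehat G$ on $M\times S^k$ as the pull-back of $G$ by $x\mapsto\lambda x$ over the unit ball, and as $g+\lambda^2e$ elsewhere. Set
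\[
\iota(G):=[M\times D^{k+1},\widehat G].
\]
In general, apply this to the $(k,0)$-family $G^{c\xi}+d\xi^2$, where $\xi\in\bR^p$ and $c>0$ is small.

The isotopy class of $\widehat G$ is independent of the large $\lambda$ and the small $c$, and it does not change under deformations. So $\iota$ is a deformation invariant, and $\iota(G+h_B)=\iota(G)\cdot B$. A $(0,k)$-family is a map $S^k\to\cR^+(M)$ which is constant near $\infty$, and for such a family $\iota=\Phi$.

\begin{lem}\label{lem:realize}
Let $n\ge5$, $k\ge1$ and $g\in\cR^+(M)$. Every element of $R_{n+k+1}(\pi)$ is $\iota(G)$ for some $(k,0)$-family $G$ with base $g$.
\end{lem}

\begin{proof}
Choose a metric $e_1$ on $\bR^k$ which is Euclidean outside a compact set and is a product near the boundary of a ball $D$. After dilating $e_1$ and $D$, the metric $G_1=g+e_1$ is psc, so it is a $(k,0)$-family. Let $G_0$ be the restriction of $\widehat G_1$ to the part of $M\times S^k$ complementary to $M\times D$. This is a psc metric on a second copy of $M\times D^k$.

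Let $G'$ be any psc metric on $M\times D$ which agrees with $G_1$ near the boundary. Extending it by $G_1$ gives a $(k,0)$-family $G$ with $\widehat G=G_0\cup G'$. By Theorem \ref{thm:stolz}(2) for $X=M\times D^k$, the classes $\iota(G)$ exhaust $R_{n+k+1}(\pi)$.
\end{proof}

\begin{lem}\label{lem:trade}
Let $G$ be a $(j,p)$-family on $M$ with base $g$, where $j\ge1$. There is a $(j-1,p+1)$-family $G'$ on $M\times B$, whose base is isotopic to $g+h_B$, such that $\iota(G')=\iota(G)\cdot B$.
\end{lem}

\begin{proof}
The metrics $G^z$ form a controlled set. Choose a pair $(h,u)$ on $B$ as in Lemma \ref{lem:slice}, and let $G'$ be the family of slices $G^z_\tau$, with parameters $(\tau,z)$. It is a $(j-1,p+1)$-family with base $g+h+du^2$. By Lemma \ref{lem:slice}(3) and \ref{para:large}, this base is isotopic to $g+h_B$, and $G+h_B$ can be deformed to $G+h$. It remains to show that $\iota(G+h)=\iota(G')$. We omit $z$ from the notation.

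For $0\le\alpha<\pi/2$ put $\ell=\tan\alpha$ and replace the last coordinate $t$ of $\bR^j$ by $\xi$, where
\[
t=\xi\cos\alpha+u(y)\sin^2\alpha.
\]
Let $F^\alpha$ be the corresponding map $M\times B\times\bR^j\to M\times\bR^j$. In the new coordinate the metric $G+h+\ell^2(dt-du)^2$ becomes
\[
H_\alpha=(F^\alpha)^*G+h+\sin^2\alpha\,(d\xi-\cos\alpha\,du)^2.
\]
It is psc by Lemma \ref{lem:slice}(2), and $H_0=G+h$. Where $G=g+dx'^2+dt^2$, the mixed terms cancel and
\[
H_\alpha=\bigl(g+h+\sin^2\alpha\,du^2\bigr)+dx'^2+d\xi^2.
\]
So $H_\alpha$ is a deformation of $(j,p)$-families as long as $\alpha$ stays in a compact subinterval of $[0,\pi/2)$.

Now let $c=\cos\alpha$ be small. Then $t=c\xi+u-c^2u$, and $H_\alpha$ differs from $G_{c\xi}+d\xi^2$ by $O(c)$ in $C^2$, uniformly. By Lemma \ref{lem:slice}(1) and \ref{para:slow}, the metrics $G_{c\xi}+d\xi^2$ form a controlled set for small $c$. Hence the segment from $H_\alpha$ to $G_{c\xi}+d\xi^2$ consists of psc metrics, and it is again a deformation. The family $G_{c\xi}+d\xi^2$ is obtained from $G'$ by suspending its first parameter. Suspending the remaining parameters shows that it has the same invariant $\iota$ as $G'$.
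\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Replacing $M$ by $M\times B$, we may assume $n\ge5$. The arguments below apply equally to every $M\times B^j$.

For $k=0$, Theorem \ref{thm:stolz}(2) with $X=M$ says that $\Phi$ is onto, and that two metrics with the same image are concordant. By Theorem \ref{thm:main} they become isotopic after multiplication by $B$. This proves the case $k=0$.

Let $k\ge1$. If $\Phi(\phi)=0$, then $\phi$ is null-concordant by Theorem \ref{thm:stolz}(1) for $X=M\times D^{k+1}$. By Proposition \ref{prp:null} its product with $B^{k+1}$ is null-homotopic. So the homomorphism of colimits is injective.

Finally, let $r\in R_{n+k+1}(\pi)$. By Lemma \ref{lem:realize}, $r=\iota(G)$ for a $(k,0)$-family $G$ with base $g$. Applying Lemma \ref{lem:trade} $k$ times, we obtain a $(0,k)$-family $\psi$ on $M\times B^k$ with
\[
\Phi(\psi)=\iota(\psi)=r\cdot B^k.
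\]
Its base is isotopic to $g+h_B+\dots+h_B$. Moving the base point along such an isotopy does not change the free homotopy class of $\psi$, and hence does not change $\Phi(\psi)$. So the homomorphism of colimits is surjective.
\end{proof}

\end{document}
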